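\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GG}{\mathfrak G}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\Fo}{\mathcal F}
\newcommand{\WW}{\mathsf W}
\newcommand{\pp}{\mathsf p}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
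\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}

\title[Kloosterman sums and supercuspidal characters]{Kloosterman sums and characters of supercuspidal representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the character of every supercuspidal representation of $\GL_n(F)$ at every regular semisimple element, for $p$-adic fields $F$ of large residual characteristic.
Earlier general formulas express these characters through Fourier transforms of orbital integrals, which they leave unevaluated.
We evaluate these Fourier transforms for all $n$, over any non-archimedean local field of odd residual characteristic $p>n$.
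To this end we factor the Fourier transform into steps indexed by Moy--Prasad depth, and compute each step in the Hall algebra of a cyclic quiver.
It follows that each character value is a sum of products of Kloosterman sums with elementary coefficients, the number of terms being bounded in terms of $n$ alone.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By the work of Howe \cite{Howe} and Moy \cite{Moy}, the supercuspidal representations of $\GL_n(F)$, for a $p$-adic field $F$ with $p>n$, come from characters of extensions of degree $n$, just as the cuspidal representations of $\GL_n(\FF_q)$ do.
Over a finite field their characters have been known since Green \cite{Green}.
Over $F$, Cunningham and Roe \cite{CR} showed, under some hypotheses, that the character of the \emph{type} of such a representation is a trace of Frobenius.
This leaves the corresponding question for the representation itself: which sums over the residue field make up its Harish-Chandra character, and how are they put together?

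The work of Murnaghan \cite{Mur}, Adler and Spice \cite{AS}, Spice \cite{Sp18,Sp21}, and Fintzen, Kaletha and Spice \cite{FKS} reduces this question to the Lie algebra.
It expresses the character through the values $\Phi(X,Y)$ of the normalized Fourier transform of the orbital integral at $X$.
These values are hard to find, and on other classical groups orbital integrals already involve hyperelliptic curves \cite{Hales}.
To our knowledge, complete evaluations of supercuspidal characters in type $A$ exist only for $n=2$ \cite{SS,Sp11} and for prime $n$ \cite{CMS,DeB97}.
For general $n$ the function $\Phi$ is known at two extremes.
For $Y$ large it is given by Waldspurger's stationary phase formula \cite[VIII.1]{Wal95}.
For $Y$ near $0$ it is governed by the Shalika germs of $X$, determined by Waldspurger \cite{Wal89} and Kivinen and Tsai \cite{KT}.

In this paper we evaluate $\Phi(X,Y)$ for all regular semisimple $X,Y\in\gl_n(F)$.
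To each rational number $r$ with denominator at most $n$ we attach a homomorphism $\WW_r$ of polynomial rings.
It is given by two explicit rules, involving only powers of $q$, roots of unity and the Kloosterman sums
\[
\Kl_m(a;\FF_{q^l})=\sum_{\substack{a_1,\dots,a_m\in\FF_{q^l}\\ a_1\cdots a_m=a}}\psi\bigl(\tr_{\FF_{q^l}/\FF_q}(a_1+\dots+a_m)\bigr).
\]
The eigenvalues of $X$ and $Y$ determine monomials $\mathbf m_X$ and $\mathbf m_Y$, and Theorem~\ref{thm:main} states that
\begin{equation}\label{eq:intro}
\Phi(X,Y)=\text{the coefficient of $\mathbf m_Y$ in }\WW_{r_N}\circ\dots\circ\WW_{r_1}(\mathbf m_X).
\end{equation}
All but at most $2n-2$ of the factors contribute only a root of unity, however large the depths of $X$ and $Y$ may be.
Combining \eqref{eq:intro} with \cite{FKS} gives the characters of all supercuspidal representations of $\GL_n(F)$, on elliptic and non-elliptic elements alike, in Theorem~\ref{thm:char}.

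Kloosterman sums were known to occur as particular character values, for instance of simple supercuspidal representations at affine generic elements \cite{Oi}.
Our result shows that for $\GL_n$ no deeper exponential sums are ever needed.
In the language of \cite{CR}, the only traces of Frobenius that enter, beyond those of rank one, are those of Deligne's Kloosterman sheaves \cite{Del77}.
We work with functions throughout and do not construct a sheaf on the loop group.
Formula \eqref{eq:intro} holds in any characteristic, provided $p$ is odd and $p>n$.
The stronger hypotheses of Theorem~\ref{thm:char} are those of \cite{FKS}.

The idea of the proof is to describe an invariant distribution \emph{at depth $r$}, by locating its support to precision $r$ and the support of its Fourier transform to precision $-r$.
For $r\ll0$ the Fourier transform of an orbital integral is described by one monomial.
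For $r\gg0$ the description lists its values.
In between, the description changes at a discrete set of depths, each time by a Fourier transform over the residue field.
The use of Moy--Prasad cosets as test functions goes back to Waldspurger, DeBacker \cite{DeB02} and Kim and Murnaghan \cite{KM}, and finite Fourier transforms are used in a similar way in \cite{CH}.
Expansions that are localized in both senses, and the Weil indices that accompany them, are due to Spice \cite{Sp18,Sp21}.
What we add is the explicit passage through every depth, including those where terms of $X$ and $Y$ interact.

\bigskip

The paper is organized as follows.
Section~\ref{sec:defs} fixes notation.
In Section~\ref{sec:descent} we compare Harish-Chandra descent with its Fourier transform.
In Section~\ref{sec:quiver} we define the basic substitution and identify it with a finite Fourier transform.
Section~\ref{sec:main} contains the proof of \eqref{eq:intro}, followed by examples for $n=2$ and $n=4$.
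We pass to the group in Section~\ref{sec:char}.

\section{Recollections and definitions}\label{sec:defs}

Let $F$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\FF_q$ of odd characteristic $p>n$.
Let $v$ be the valuation of $\bar F$ with $v(\varpi)=1$.
Fix a character $\psi$ of $F$ that is trivial on the maximal ideal but not on the integers, and use the same letter for the induced character of $\FF_q$.
Extensions $E/F$ of degree at most $n$ are tame, so $\psi_E=\psi\circ\tr_{E/F}$ has the same property.

\subsection{Orbital integrals}

By a \emph{matrix algebra} we mean $\g=\prod_i\End_{E_i}(V_i)$, where the $E_i$ are field extensions of $F$ and $V=\bigoplus V_i$ has dimension at most $n$ over $F$.
Put $G=\g^\times$ and $\pair XY=\tr_F(XY\mid V)$.
Nondegenerate subspaces of $\g$ carry their self-dual measures, and $G$ carries the Haar measure that agrees with that of $\g$ near $1$.
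We regard distributions as generalized functions, and write $\DD(\g)$ for the $G$-invariant ones.
Set $\hat f(X)=\int f(Y)\psi\pair XY\,dY$ and $\hat T(f)=T(\hat f)$.
The inverse of $T\mapsto\hat T$ is $T\mapsto\check T$.

For semisimple $X$, let $\g_X$ be its centralizer.
Put $\Delta_\m(X)=|\det_F(\ad X\mid\m)|^{1/2}$, and omit $\m$ when it is $\g_X^\perp$.
For regular semisimple $X$ put
\[
O_X(f)=\Delta(X)\int_{G/G_X}f(gXg^{-1})\,dg .
\]
On the regular semisimple set $\hat O_X$ is a locally constant function \cite{HC}, \cite[Theorem A.1.2]{AD}.
Our goal is to compute
\[
\Phi(X,Y)=\Delta(Y)\,\hat O_X(Y).
\]

Let $Q(w)=\frac12\beta(w,w)$ be a nondegenerate quadratic form.
If a lattice $L$ contains its $\beta$-dual, then $\int_L\psi(Q(w))\,dw$, for the $\beta$-self-dual measure, is the Weil index of $Q$ \cite{Weil}.
It is a fourth root of unity, multiplicative in $Q$ and trivial on hyperbolic forms.
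For commuting semisimple $X,Y\in\g$, let $\GG_\g(X,Y)$ be the Weil index of $W\mapsto\frac12\pair{[X,W]}{[W,Y]}$ on $\g$ modulo the radical.

\subsection{Homogeneous elements}

Let $C$ be the group of $\xi\in\bar F^\times$ such that $\xi^N\in\varpi^\ZZ$ for some $N$ prime to $p$.
If $E/F$ is tame, then $C\cap E$ maps isomorphically onto $E^\times/(1+\mathfrak p_E)$.
So every $\xi\in E$ has a unique expansion $\xi=\sum_s\xi_s$, in which $\xi_s$ is zero or an element of $C\cap E$ of valuation $s$.
The expansion is Galois equivariant.

A semisimple $Y\in\g$ thus has an expansion $Y=\sum Y_s$ with $Y_s\in F[Y]$, and $\g_Y=\bigcap\g_{Y_s}$.
We put $Y_{<r}=\sum_{s<r}Y_s$, and call $Y$ \emph{homogeneous of degree $s$} if $Y=Y_s$.
A \emph{wall} is a rational number with denominator at most $n$, and a \emph{gap} is the open interval between two consecutive walls.
If $Y_s\ne0$ then $s$ is a wall.

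\subsection{Norms}

A \emph{norm} $x$ for $\g$ is a direct sum of additive ultrametric norms on the $V_i$, with $x(ce)=v(c)+x(e)$ for $c\in E_i$.
Every norm has a splitting basis.
A norm defines a graded module $\gr V$ and the Moy--Prasad lattices $\g_{x,s}\supseteq\g_{x,s+}$, and the dual of $\g_{x,s}$ is $\g_{x,(-s)+}$.
We drop $x$ when it is fixed, and put $\m_s=\m\cap\g_s$ for a subspace $\m$.
For a distribution $T$, let $T_s(Y)$ be its mean value on $Y+\g_s$, and likewise for $s+$.
We write $C(\g_s/\g_{s'})$ for the functions supported on $\g_s$ and invariant under $\g_{s'}$.

A norm is \emph{adapted} to commuting semisimple elements if it is a norm for their common centralizer.
After a tame extension of scalars it then has a splitting basis of common eigenvectors.
So the decompositions of $\g$ defined by these elements are compatible with the filtration.
If $Y$ is homogeneous of degree $b$, its distinct eigenvalues differ by elements of valuation $b$.
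Hence $\ad Y$ maps $\m_s$ bijectively onto $\m_{s+b}$, where $\m=\g_Y^\perp$.

\begin{lemma}\label{lem:perturb}
Let $\bar N\in\g_{x,r}/\g_{x,r+}$ act nilpotently on $\gr V$.
There are norms $x'$ arbitrarily close to $x$ such that $\g_{x',r+}$ is the set of elements of $\g_{x,r}$ that map $\ker\bar N^i$ into $\ker\bar N^{i-1}$ for all $i\geq1$.
\end{lemma}

\begin{proof}
Lift a homogeneous basis of $\gr V$ compatible with these kernels to a splitting basis.
Lower by $i\epsilon$ the norm of each basis vector that first appears in $\ker\bar N^i$, for a small $\epsilon>0$.
\end{proof}

\subsection{Parabolic induction}

Let $V=V'\oplus V''$ be a vector space over $E$ and let $P$ be the stabilizer of $V'$.
Give $\fn=\Hom(V'',V')$ and $\bar\fn=\Hom(V',V'')$ dual measures.
For invariant distributions $T'$ on $\End V'$ and $T''$ on $\End V''$, put
\[
T'*T''=\int_{G/P}g\cdot(T'\otimes T''\otimes1_\fn\otimes\delta_{\bar\fn})\,dg .
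\]
The integrand is a density on $G/P$, and on the open cell $1+\bar\fn$ we use the measure of $\bar\fn$.
This is the usual associative induction product.
It visibly commutes with the Fourier transform.

Let $\delta_k$ be the Dirac mass at $0\in\gl_k(E)$, and let $\lambda_k=\hat\delta_k$ be the constant function $1$.
Then $\lambda_j*\lambda_k$ is the locally integrable function
\[
Y\mapsto\sum_{V'}|\det(\ad Y\mid\Hom(V',V/V'))|^{-1},
\]
where $V'$ runs over the $Y$-stable subspaces of dimension $j$.
Passing to $Y$-stable complements shows that the $\lambda_k$ commute with one another.
Hence so do the $\delta_k$.

\section{Descent}\label{sec:descent}

\subsection{Two kinds of descent}

Let $Y\ne0$ be homogeneous of degree $b$, and put $\m=\g_Y^\perp$.
Let $U$ be the open and closed set of $Z\in\g_Y$ whose eigenvalues all have valuation greater than $b$.
The map $G\times U\to\g$, $(g,Z)\mapsto\Ad(g)(Y+Z)$, is a submersion.
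So, following Harish-Chandra, we may restrict $T\in\DD(\g)$ to $Y+U$.
Define $\res_YT\in\DD(\g_Y)$ to be zero outside $U$, and
\[
(\res_YT)(Z)=\Delta(Y)\,T(Y+Z)\qquad(Z\in U).
\]
If $Y$ is any semisimple element with a finite expansion, let $\res_Y$ be the composite of the maps $\res_{Y_s}$ for its nonzero terms, applied in order of increasing degree.
Thus $\res_0$ is the identity.
The second kind of descent is
\[
\res^XT=(\res_X\check T)^\wedge .
\]

Given a norm, put $K=1+\g_{0+}$ and $K_Y=K\cap\g_Y$.
Let $\mu^K_Z$ be the image of the Haar measure of $K$ under $k\mapsto\Ad(k)Z$.
We will use repeatedly that a self-map of a lattice which differs from the identity by a strict contraction is a bijective isometry, and so preserves measure.

\begin{lemma}\label{lem:slice}
Let $Y\neq0$ be homogeneous of degree $b$, and fix a norm adapted to $Y$.
\begin{enumerate}[label=(\alph*)]
\item Every element of $Y+\g_{b+}$ is $K$-conjugate into $Y+\g_{Y,b+}$.
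For any $K$-invariant $T$, the distribution $\res_YT$ is defined on $\g_{Y,b+}$, and
\begin{equation}\label{eq:pos}
(\res_YT)_s(Z)=\Delta(Y)\,T_s(Y+Z)\qquad(Z\in\g_{Y,b+},\ s>b).
\end{equation}
\item We have $\res_Y\mu^K_{Y+Z}=\Delta(Y)^{-1}\mu_Z^{K_Y}$ for $Z\in\g_{Y,b+}$.
If $Z\in U$ and $Y+Z$ is regular semisimple, then $\res_YO_{Y+Z}=O_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write elements of $\g_{b+}$ as $[W,Y]+Z$, with $W\in\m_{0+}$ and $Z\in\g_{Y,b+}$.
The map
\[
[W,Y]+Z\longmapsto\Ad(1+W)(Y+Z)-Y
\]
differs from the identity by the strict contraction $[W,Z]-[W,Y+Z]W(1+W)^{-1}$.
So it is an isometry, and pulling back along it commutes with $T\mapsto T_s$.
The pullback of the $K$-invariant function $T_s$ is independent of $W$.
This gives (a).

Multiplication $(1+\m_{0+})\times K_Y\to K$ preserves measure, and $W\mapsto[W,Y]$ has Jacobian $\Delta(Y)^2$.
This gives the first formula of (b).
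Semisimple elements of $Y+U$ have leading term $Y$, so they can be conjugate only under $G_Y$.
Hence $\res_YO_{Y+Z}$ is a multiple of $O_Z$.
The same Jacobian shows that the multiple is $1$, since $\Delta_\m(Y+Z)=\Delta(Y)$.
\end{proof}

Let $X\neq0$ be homogeneous of degree $-a$ and put $\m=\g_X^\perp$.
The Fourier transform of \eqref{eq:pos} says that, for $s\le a$ and $\varphi\in C(\g_{X,s}/\g_{X,a})$,
\begin{equation}\label{eq:mom}
(\res^XT)(\varphi)=\Delta(X)\,T\bigl(\psi\pair{-X}{\cdot}\,(\varphi\otimes1_{\m_s})\bigr).
\end{equation}

\subsection{Exchanging the order of descent}

The next result is a form of the stationary phase arguments of \cite{Wal95,Sp18,Sp21}.
We prove it directly in the range that we need.

\begin{proposition}\label{prop:exchange}
Let $Y$ be homogeneous of degree $b$.
Let $X$ be a semisimple element commuting with $Y$, whose terms have degree at most $-a$, where $a>b$.
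Fix a norm for $\h=\g_X\cap\g_Y$.
For $T\in\DD(\g)$ and $\varphi\in C(\h_{b+}/\h_a)$,
\[
(\res^X\res_YT)(\varphi)=\psi\pair XY\,\GG_\g(X,Y)\,(\res_Y\res^XT)(\varphi).
\]
\end{proposition}

\begin{proof}
We may assume that $X$ and $Y$ are nonzero and, after increasing $a$, that $X_{-a}\ne0$.
Suppose first that $X=X_{-a}$.
Write $\g=\h\oplus\fa\oplus\fb\oplus\fc$, where
\[
\fa=\g_X\cap\g_Y^\perp,\qquad\fb=\g_X^\perp\cap\g_Y,\qquad\fc=\g_X^\perp\cap\g_Y^\perp .
\]
By \eqref{eq:pos} and \eqref{eq:mom}, both sides make sense for $K$-invariant $T$ and depend only on its restriction to $C(\g_b/\g_{a+})$.
So we may take $T=\hat\mu_\Xi^K$ with $\Xi\in\g_{-a}$.

Suppose that $\Xi\notin X+\g_{(-a)+}$.
Then the right side vanishes.
Averaging over $1+\g_{a-b}$ shows that $T$ vanishes on $Y+\g_{b+}$ unless $[\Xi,Y]\in\g_{(b-a)+}$, that is, unless $\Xi\in\g_Y+\g_{(-a)+}$.
In the latter case the projection of $\Xi+\g_{(-a)+}$ to $\g_Y$ misses $X+\g_{(-a)+}$.
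So the left side vanishes in either case.

By Lemma~\ref{lem:slice} we may now assume that $\Xi\in X+\g_{X,(-a)+}$, and then $\res_Y\res^XT$ is represented on our test functions by
\begin{equation}\label{eq:rhs}
Z\mapsto\Delta_\fa(Y)\,\Delta_{\fb\oplus\fc}(X)^{-1}\,\psi\pair{-X}{Y+Z}\int_{K_X}\psi\pair{\Ad(k)\Xi}{Y+Z}\,dk .
\end{equation}
Give $M=\g_X^\perp\oplus\fb$ the norm $\nu(W,B)=\min(x(W),x(B)-b)$, where $x(\cdot)$ denotes depth in $\g$.
Since $K=K_X(1+(\g_X^\perp)_{0+})$, formula \eqref{eq:mom} shows that $\res^X\res_YT$ is represented by
\begin{equation}\label{eq:lhs}
Z\mapsto\Delta_\fb(X)\,\Delta_{\fa\oplus\fc}(Y)\,\psi\pair{-X}Z\int_{K_X}\int_{M_{0+}}\psi(\Omega(w))\,dw\,dk ,
\end{equation}
where $\Omega(W,B)=\pair{\Xi'}{\Ad(1+W)(Y+Z+B)}$ and $\Xi'=\Ad(k)\Xi$.

Expand $\Omega$ as a power series.
Its linear part vanishes, because $\Xi'$ and $[Y+Z,\Xi']$ lie in $\g_X$.
On replacing $(\Xi',Y+Z)$ by $(X,Y)$, its quadratic part becomes
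\[
Q(W,B)=\pair{[X,W_\fb]}B+\tfrac12\pair{[X,W_\fc]}{[W_\fc,Y]}.
\]
For the bilinear form $\beta$ of $Q$, the dual of $M_s$ is $M_{(a-b-s)+}$.
The part of $\Omega-\Omega(0)-Q$ of degree $j$ comes from a $j$-linear form of valuation at least $b-a+\sum\nu(w_i)$, with strict inequality when $j=2$.
Symmetrize each of these forms in two arguments, and substitute $w$ for the others.
This gives
\[
\Omega(w)=\Omega(0)+\tfrac12\beta(w,(1+S_w)w),
\]
where $S_w$ is $\beta$-self-adjoint and raises $\nu$ by at least a fixed $\epsilon>0$, and $S_w-S_{w'}$ raises $\nu$ by at least $\nu(w-w')$.
As $p$ is odd, the binomial series defines $w\mapsto(1+S_w)^{1/2}w$.
This map differs from the identity of $M_{0+}$ by a strict contraction, and it transforms $Q$ into $\Omega-\Omega(0)$.
The lattice $M_{0+}$ contains its dual, and the first summand of $Q$ is hyperbolic.
Therefore
\[
\int_{M_{0+}}\psi(\Omega(w))\,dw=\psi\pair{\Xi'}{Y+Z}\,\GG_\g(X,Y)\,\Delta_\fb(X)^{-2}\Delta_\fc(X)^{-1}\Delta_\fc(Y)^{-1}.
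\]
Substituting in \eqref{eq:lhs} and comparing with \eqref{eq:rhs} proves the homogeneous case.

In general write $X=X'+X_{-a}$ and use induction on the number of terms.
Formula \eqref{eq:mom} for $X_{-a}$ replaces $\varphi$ by a function in $C(\h'_{b+}/\h'_{a+})$, where $\h'=\g_{X'}\cap\g_Y$.
The inductive hypothesis for $X'$ applies to this function.
We then apply the homogeneous case in $\g_{X'}$.
It remains to see that $\GG_\g(X,Y)=\GG_\g(X',Y)\,\GG_{\g_{X'}}(X_{-a},Y)$.
On $\g_{X'}^\perp$ we have $\ad X=(1+S)\ad X'$, where $S$ is self-adjoint, topologically nilpotent and commutes with $\ad X'$ and $\ad Y$.
So $(1+S)^{1/2}$ identifies the two quadratic forms on that space.
\end{proof}

\section{Fourier transforms on cyclic quivers}\label{sec:quiver}

Throughout this section $r=d/m$ is in lowest terms, with $m\geq1$ prime to $p$.
All identities are graded, and we discard terms of degree greater than $n$.

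\subsection{Main definition}

For $y\in\bar\FF_q$ put $f(y)=[\FF_q(y):\FF_q]$.
Put $\deg y=mf(y)$ if $y\ne0$, and $\deg0=1$.
For each Frobenius orbit of $y$ and each $k\ge1$, take variables $h^+_{y,k}$ and $h^-_{y,k}$ of degree $k\deg y$.
Set
\[
H_y^\pm=1+\sum_{k\geq1}h^\pm_{y,k}\,u^{k\deg y}.
\]
For $y\in\FF_{q^l}^\times$, define polynomials $\pp^\pm_l(y)$ by
\[
\log H_y^\pm=\sum_{j\ge1}\frac{(\pm1)^{j-1}}j\,\pp^\pm_{jf(y)}(y)\,u^{j\deg y}.
\]
Finally, put $\rho_k=\lfloor kr\rfloor+1-kr$, and define polynomials $A_k$ and $\alpha_l$ by
\begin{gather*}
A_k=\sum_{0=k_0<\dots<k_t=k}(-1)^t(1-q^{k_{t-1}-k})\prod_{i=1}^tq^{(k_i-k_{i-1})\rho_{k_i}}\,h^+_{0,k_i-k_{i-1}},\\
\log\Bigl(1+\sum_{l\ge1}A_{ml}\,u^{ml}\Bigr)=\sum_{l\ge1}\frac{\alpha_l}l\,u^{ml}.
\end{gather*}
Related sums over compositions appear in the formulas for Shalika germs in \cite{KT}.

\begin{definition}\label{def:W}
Let $\WW:\mathbb C[h^-]\to\mathbb C[h^+]$ be the graded algebra homomorphism given by
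\begin{align}
\WW(H_0^-)&=\prod_yH_y^+,\tag{W1}\label{W1}\\
\WW(\pp^-_l(z))&=\frac{(-1)^{ml}}{q^{(m-1)l/2}}\Bigl(\frac{\alpha_l}{q^l-1}+(-1)^m\sum_{y\in\FF_{q^l}^\times}\Kl_m(yz;\FF_{q^l})\,\pp^+_l(y)\Bigr).\tag{W2}\label{W2}
\end{align}
The product runs over all Frobenius orbits in $\bar\FF_q$, including $0$, and $z\in\FF_{q^l}^\times$.
\end{definition}

These rules determine $\WW$, since the $h^-_{0,k}$ and the $\pp^-_l(z)$, with $z$ taken up to Frobenius, freely generate $\mathbb C[h^-]$.

\subsection{The Hall algebra}

An \emph{object} is a finitely generated $\frac1m\ZZ$-graded module $M$ over $\gr F=\FF_q[\varpi^{\pm1}]$, together with an endomorphism $\bar Y$ of degree $r$.
This is the same as a representation of the cyclic quiver with vertices $s\in\frac1m\ZZ/\ZZ$ and arrows $s\to s+r$.
Call $M$ \emph{balanced} if $\dim M_s$ is independent of $s$.
Put
\[
n_s(M)=\sum_{s<s'\le s+r}\dim M_{s'}-r\operatorname{rank}M ,
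\]
where for $r<0$ the sum means minus the sum over $s+r<s'\le s$.
The numbers $n_s(M)$ have sum zero over the vertices.
They all vanish if and only if $M$ is balanced.

Let $\HH_r$ be the space of functions on isomorphism classes of objects, with the product
\[
(t'*t'')(M)=\sum_{M'\subseteq M}q^{\sum_s\dim M'_s\cdot n_s(M/M')}\,t'(M')\,t''(M/M'),
\]
summed over subobjects.
The exponent is bilinear, so the product is associative.
The exponent vanishes if $M'$ or $M/M'$ is balanced.

A norm for a matrix algebra $\g$ is \emph{special} if its values on $V_i$ lie in $v(E_i^\times)+\ZZ r$.
For $T\in\DD(\g)$, a special norm $x$, and $Y\in\g_{x,r}$, put
\[
t^r_T(\gr V,\bar Y)=q^{-r(\dim_F\g-\dim_FV)/2}\,T_{r+}(Y).
\]
When $\g=\gl_k(F)$ the normalizing factor is $q^{-r\binom k2}$.
In this case $t^r_T\in\HH_r$, because isomorphisms of graded modules lift to isometries.
Define $\Fo:\HH_{-r}\to\HH_r$ in rank $k$ by
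\[
(\Fo t)(M,\bar Y)=q^{-rk(k-1)}\vol(\g_{x,(-r)+})\sum_{\bar X}t(M,\bar X)\,\psi(\tr\bar X\bar Y),
\]
where $M=\gr V$ and $\bar X$ runs over the endomorphisms of degree $-r$.
Up to normalization this is the usual Fourier transform of Hall algebras \cite{Lus}.

\begin{lemma}\label{lem:hall}
The maps $T\mapsto t^r_T$ and $\Fo$ are multiplicative, and $t^r_T=\Fo(t^{-r}_{\check T})$.
\end{lemma}

\begin{proof}
The $K$-orbits on $G/P$ correspond to graded submodules $M'\subseteq\gr V$.
Choose $V'$ lifting $M'$ and a complement compatible with the norm.
The orbit of $V'$ is $(1+\bar\fn_{0+})V'$.
Its contribution to $(T'*T'')_{r+}(Y)$ is zero unless $\bar Y$ preserves $M'$.
In that case it is $\vol(\bar\fn_{0+})/\vol(\bar\fn_{r+})$ times the product of the mean values of $T'$ and $T''$.
This ratio of volumes is the power of $q$ in the definition of $*$, multiplied by $q^{r\dim V'\dim V''}$, and the normalizing factors absorb the latter.

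In $\Fo(t'*t'')$, sum first over the $\fn$-component of $\bar X$.
This gives zero unless $\bar Y$ preserves $M'$.
The remaining constants agree with those of $\Fo t'*\Fo t''$, because $\vol(\fn_{-r})\vol(\bar\fn_{r+})=1$.
The last assertion follows from $T_{r+}(Y)=\check T(\psi\pair\cdot Y\,1_{\g_{-r}})$.
\end{proof}

\subsection{Blocks}

Every object is canonically a direct sum of \emph{blocks}, indexed by the Frobenius orbits of the eigenvalues $y$ of $\bar Y^m\varpi^{-d}$.
The block $y=0$ consists of the nilpotent objects, and the other blocks are balanced.
So if $t'$ and $t''$ are supported on disjoint sets of blocks, they commute and $(t'*t'')(M'\oplus M'')=t'(M')t''(M'')$.

The same orbits index the Galois orbits of homogeneous elements $\eta\in C\cup\{0\}$ of degree $r$, with $y$ the residue of $\eta^m\varpi^{-d}$.
The field $F_y=F(\eta)$ has degree $\deg y$.
Since $p\nmid m$, the endomorphism $\bar Y$ has a Jordan decomposition.
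On the block $y$, its semisimple part makes $M$ a graded module over $\gr F_y$.
This identifies the block $y$ with the category of nilpotent objects over $F_y$.

Consequently every object has the form $(\gr V,\bar Y+\bar N)$, where $Y$ is homogeneous of degree $r$, the norm $x$ is special for $\g_Y$, and $\bar N\in\g_{Y,r}/\g_{Y,r+}$ is nilpotent.
Moreover,
\begin{equation}\label{eq:block}
t^r_T(\bar Y+\bar N)=t^r_{\res_YT}(\bar N).
\end{equation}
This is trivial if $Y=0$.
Otherwise, apply Lemma~\ref{lem:perturb} in $\g_Y$.
If $x'$ is close enough to $x$, then $N\in\g_{Y,x',r+}$ and $\g_{x,r+}=\g_{x',s}$ for some $s>r$.
Now use \eqref{eq:pos} for $x'$, together with $\Delta(Y)=q^{-r(\dim\g-\dim\g_Y)/2}$.

Define $\iota^+:\mathbb C[h^+]\to\HH_r$ and $\iota^-:\mathbb C[h^-]\to\HH_{-r}$ by
\[
\iota^+(h^+_{y,k})=q^{r\binom k2\deg y}\,t^r_{\lambda_k},\qquad
\iota^-(h^-_{z,k})=q^{r\binom k2\deg z}\,t^{-r}_{\delta_k}.
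\]
Here the functions on the right are formed over the field of the block, restricted to nilpotent objects, and then viewed as functions supported on that block.
By Lemma~\ref{lem:hall} and the remarks above, $\iota^\pm$ are well-defined algebra homomorphisms.
On a polynomial they are given by the same recipe, applied to the corresponding distribution.

The function $\iota^+(h^+_{y,k})$ is the characteristic function of the objects of rank $k\deg y$ in the block $y$.
For $z\ne0$ and $f=f(z)$, the lattice $\gl_k(F_z)_{(-r)+}$ has volume $q^{f(d-1/2)k^2}$.
Hence
\begin{equation}\label{eq:ss}
\iota^-(h^-_{z,k})=q^{(1/2-d)fk}\cdot q^{f\binom k2}1_{z,k},
\end{equation}
where $1_{z,k}$ is the characteristic function of the semisimple object of length $k$ in the block $z$.

\subsection{The finite Fourier transform}

For an object $M$, put $\kappa_s=\dim\ker(\bar Y\mid M_s)$.
Let
\[
B(M)=\prod_s\prod_{i=1}^{\kappa_s}(1-q^i)
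\]
if $M$ is balanced, and let $B(M)=0$ otherwise.

\begin{lemma}\label{lem:A}
If $k$ is a positive multiple of $m$, then $\iota^+(A_k)$ is the restriction of $B$ to the nilpotent objects of rank $k$.
\end{lemma}

\begin{proof}
Write $h_k=\iota^+(h^+_{0,k})$, with $h_0=1$.
Let $d_j$ be supported on the objects of rank $j$ with $\bar Y=0$, with value
\[
d_j(M)=(-1)^j\prod_sq^{\beta_s(\beta_s+1)/2+\beta_sn_s(M)},\qquad\beta_s=\dim M_s .
\]
Let $M$ be nilpotent of any rank $k\geq1$.
For real $a$, the $q$-binomial theorem gives
\begin{equation}\label{eq:qbin}
\sum_{j=0}^kq^{-ja}(d_j*h_{k-j})(M)=\prod_s\prod_{i=1}^{\kappa_s}\bigl(1-q^{i+n_s(M)-a}\bigr).
\end{equation}
Take $a=\rho_k$, or $a=0$ if $m\mid k$.
Then $a\equiv n_s\equiv-kr$ modulo $\ZZ$.
So the product vanishes as soon as $n_s<a\le n_s+\kappa_s$ for some $s$.

If $M$ is not balanced, then the $n_s$ take both signs, so $\min n_s<a\le\max n_s$.
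Going around the cycle, we find $s$ with
\[
n_s<a\le n_{s-1/m}=n_s+\dim M_s-\dim M_{s+r}\le n_s+\kappa_s ,
\]
and the product vanishes.
If $M$ is balanced, then $\rho_k=1$ and some $\kappa_s$ is positive.
The product then vanishes for $a=\rho_k$ and equals $B(M)$ for $a=0$.

The case $a=\rho_k$ of \eqref{eq:qbin} therefore gives $d_k=-\sum_{j<k}q^{(k-j)\rho_k}d_j*h_{k-j}$, whence
\[
d_k=\sum_{0=k_0<\dots<k_t=k}(-1)^t\prod_iq^{(k_i-k_{i-1})\rho_{k_i}}h_{k_i-k_{i-1}} .
\]
For $m\mid k$, the case $a=0$ shows that the restriction of $B$ is
\[
\sum_{j\le k}d_j*h_{k-j}=\sum_{j<k}(1-q^{k-j})\,d_j*h_{k-j}=\iota^+(A_k).\qedhere
\]
\end{proof}

We need two results on finite general linear groups.
The first is Green's \cite{Green}, \cite[Ch.~IV]{Mac}.
Under parabolic induction, the class functions on the groups $\GL_l(\FF_q)$ form a tensor product of rings of symmetric functions, one for each Frobenius orbit $y\ne0$.
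The complete symmetric function $h_k(y)$ is the characteristic function of the matrices of size $kf(y)$ with eigenvalues in that orbit.
The elementary symmetric function $e_k(y)$ is $q^{f(y)\binom k2}$ times the characteristic function of the semisimple ones.
For a character $\chi$ of $\FF_{q^l}^\times$, the power sums give a virtual character
\[
R_\chi=\sum_{y\in\FF_{q^l}^\times}\chi(y)\,p_{l/f(y)}(y).
\]
The cuspidal support of each constituent $\pi$ of $R_\chi$ consists of copies of one representation, which is the trivial character of $\GL_1$ only if $\chi=1$.

The second result is Kondo's \cite{Kondo}.
Combined with the Hasse--Davenport relation, it says that these constituents satisfy
\begin{equation}\label{eq:kondo}
\sum_{g\in\GL_l(\FF_q)}\psi(\tr g)\,\pi(g)=(-1)^lq^{\binom l2}\tau(\chi),\qquad
\tau(\chi)=-\sum_{a\in\FF_{q^l}^\times}\chi(a)\,\psi(\tr a).
\end{equation}
On invertible objects, the argument below is essentially Zelingher's evaluation of matrix Kloosterman sums \cite{Zel}.
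Lemma~\ref{lem:A} supplies the nilpotent contribution.

\begin{theorem}\label{thm:finite}
We have $\Fo\circ\iota^-=\iota^+\circ\WW$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:hall}, $\Fo\iota^-(h^-_{0,k})=q^{r\binom k2}t^r_{\lambda_k}$ is the characteristic function of all objects of rank $k$.
Decomposing it into blocks gives \eqref{W1}.

A balanced object of rank $ml$ in $\HH_r$ is given by $l\times l$ matrices $Y_1,\dots,Y_m$, and one in $\HH_{-r}$ by matrices $X_1,\dots,X_m$.
The pairing is $\sum\tr X_iY_i$.
Taking the products $Y_m\cdots Y_1$ and $X_1\cdots X_m$ identifies the functions on invertible objects, in either algebra, with Green's algebra.
By \eqref{eq:ss},
\[
\iota^+(\pp_l^+(y))=p_{l/f(y)}(y),\qquad\iota^-(\pp^-_l(z))=q^{(1/2-d)l}\,p_{l/f(z)}(z).
\]
On balanced objects of rank $ml$, the constant in the definition of $\Fo$ is $q^{dl-ml^2/2}$.
Put $\zeta=(-1)^mq^{d-m/2}$.

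Let $\chi\ne1$, and let $\pi$ be a constituent of $R_\chi$.
Consider the operator $\sum_{X\in\GL_l}\pi(X)\psi(\tr XY)$.
If $Y$ is invertible, it is $\pi(Y^{-1})$ times the scalar \eqref{eq:kondo}.
If $Y$ is singular, it is right invariant under the group fixing pointwise a hyperplane that contains the image of $Y$.
This group has no fixed vector in $\pi$, because of the cuspidal support, so the operator is zero.
Applying this to each $X_i$ gives
\begin{equation}\label{eq:chi}
\Fo R_\chi=\zeta^l\,\tau(\chi)^m\,R_{\chi^{-1}}\qquad(\chi\ne1).
\end{equation}

For $\chi=1$, let $I_l$ be the characteristic function of the invertible objects of rank $ml$.
Then $R_1$ is the coefficient of $w^l/l$ in $\log\sum_lI_lw^l$.
If $\dim\ker Y=\kappa$, M\"obius inversion over the subspaces of $\ker X$ gives
\[
\sum_{X\in\GL_l}\psi(\tr XY)=\sum_i\binom\kappa i_q(-1)^{l-i}q^{\binom{l-i}2+li}=(-1)^lq^{\binom l2}\prod_{i=1}^\kappa(1-q^i).
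\]
So $\Fo I_l=\zeta^lB$ in rank $ml$.
Since $B$ depends only on the nilpotent block, Lemma~\ref{lem:A} gives $\Fo I_l=\zeta^l\sum_j\iota^+(A_{mj})*I_{l-j}$, where $A_0=1$.
Taking logarithms yields
\begin{equation}\label{eq:triv}
\Fo R_1=\zeta^l\bigl(R_1+\iota^+(\alpha_l)\bigr).
\end{equation}
Now $\tau(1)=1$, and $\tau(\chi)^m=(-1)^m\sum_a\chi(a)\Kl_m(a;\FF_{q^l})$.
Multiply \eqref{eq:chi} and \eqref{eq:triv} by $\chi(z)^{-1}$ and average over $\chi$.
The result is \eqref{W2}.
\end{proof}

\section{Fourier transforms of orbital integrals}\label{sec:main}

\subsection{The substitutions}\label{ssec:subst}

Let $c$ be real.
A \emph{$c$-node} $\nu$ is a Galois orbit of pairs $(\xi,\eta)\in\bar F^2$ such that $E_\nu=F(\xi,\eta)$ has degree at most $n$, with $\xi=\xi_{<-c}$ and $\eta=\eta_{<c}$.
A \emph{$c$-pair} is a pair of commuting semisimple elements $X,Y\in\gl_n(F)$ with $X=X_{<-c}$ and $Y=Y_{<c}$.
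A $c$-pair gives a decomposition $F^n\cong\bigoplus_\nu E_\nu^{k_\nu}$, and its centralizer is $\h=\prod\gl_{k_\nu}(E_\nu)$.

If $c$ is not a wall, let $R_c$ be the polynomial ring over $\mathbb C$ in variables $\lambda_{\nu,k}$ of degree $k[E_\nu:F]\le n$, where $\nu$ is a $c$-node and $k\geq1$.
It depends only on the gap containing $c$.
A monomial \emph{belongs to} a $c$-pair if, for each $\nu$, the indices $k$ of its factors $\lambda_{\nu,k}$ add up to $k_\nu$.
Such a monomial defines a distribution on $\h$: read $\lambda_{\nu,k}$ as $\lambda_k$ on $\gl_k(E_\nu)$, and multiply the factors with the same $\nu$ by parabolic induction.
For $P\in R_c$, let $P_{X,Y}\in\DD(\h)$ be the sum of the terms of $P$ that belong to $(X,Y)$.

Let $r$ be a wall, and let $r^-$ and $r^+$ lie in the gaps just below and just above it.
Fix an $r$-node $\omega$, represented by $(\xi,\eta)$, and put $E=E_\omega$.
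Write $e(E/F)\,r=d/m$ in lowest terms, and choose a uniformizer $\varpi_E\in C\cap E$.
\begin{itemize}
\item The $r^-$-nodes over $\omega$ are the $\nu=(\xi+\xi',\eta)$, with $\xi'$ homogeneous of degree $-r$.
Let $z$ be the residue of $\xi'^m\varpi_E^d$, and put
\[
h^-_{z,k}=q^{r[E_\nu:F]\binom k2}\,\lambda_{\nu,k}.
\]
\item The $r^+$-nodes over $\omega$ are the $\nu=(\xi,\eta+\eta')$, with $\eta'$ homogeneous of degree $r$.
Let $y$ be the residue of $\eta'^m\varpi_E^{-d}$, and put
\[
h^+_{y,k}=\varepsilon_\nu^k\,q^{r[E_\nu:F]\binom k2}\,\lambda_{\nu,k},\qquad
\varepsilon_\nu=\psi_{E_\nu}(\xi\eta')\,\GG_{\End_{F(\eta)}(E_\nu)}(\xi,\eta').
\]
\end{itemize}

\begin{definition}\label{def:Wr}
The homomorphism $\WW_r:R_{r^-}\to R_{r^+}$ is given, on the variables over each $r$-node $\omega$, by Definition~\ref{def:W}, applied to the residue field of $E_\omega$, the character $\psi_{E_\omega}$ and the fraction $d/m$.
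\end{definition}

\subsection{Between two walls}

Let $\h$ be a matrix algebra.
We call $S\in\DD(\h)$ \emph{negligible} on a gap $I$ if $S(1_{\h_{x,s}})=0$ for all norms $x$ and all $s\in I$.
The next lemma carries information from one end of a gap to the other.
Its first step is the descent argument familiar from \cite{DeB02}.

\begin{lemma}\label{lem:gap}
For a gap $I=(r,r')$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $S$ is negligible on $I$.
\item $t^r_S$ vanishes on nilpotent objects.
\item $t^{-r'}_{\check S}$ vanishes on nilpotent objects.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) holds for $S$ and $I$ if and only if it holds for $\check S$ and $-I$.
So it suffices to compare (a) and (b).

Assume (a), and let $\bar N$ be nilpotent.
By Lemma~\ref{lem:perturb}, the sum of $t^r_S(\bar N')$ over those $\bar N'$ that map each $\ker\bar N^i$ into $\ker\bar N^{i-1}$ is zero.
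Each such $\bar N'$ satisfies $\ker\bar N'^i\supseteq\ker\bar N^i$.
If equality holds for all $i$, then $\bar N'$ has the same graded Jordan type as $\bar N$, and is conjugate to it.
Descending induction on $\sum_{i\le n}\operatorname{rank}\ker\bar N^i$ gives (b).

Assume (b), and let $L=\h_{x,s}$ with $s\in I$.
It is enough to find a special norm $x'$ with
\[
\h_{x',r+}\subseteq L\subseteq\h_{x',r}.
\]
Indeed, eigenvalues of elements of $L$ have valuation greater than $r$, so $L$ is then a union of nilpotent cosets.
We may treat each factor $\gl_k(E)$ separately, and rescale so that $v(E^\times)=\ZZ$.
In a splitting basis $L=(\mathfrak p_E^{l_{ij}})$.
Consider the system
\[
l_{ij}-1\le t-x_i'+x'_j\le l_{ij}\qquad(1\le i,j\le k)
\]
in real unknowns $x_i'$.
A system of difference inequalities is solvable if and only if the bounds have nonnegative sum around each simple cycle.
Here these conditions read $A+bt\ge0$, with $A,b\in\ZZ$ and $|b|\le k$.
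They hold at $t=s$ and can change only at walls, so they hold at $t=r$.
Take a solution for $t=r$, and round each $x_i'$ down to $\ZZ+\ZZ r$.
The result is still a solution, and it defines the required norm.
\end{proof}

\subsection{The formula}

Let $X,Y\in\gl_n(F)$ be regular semisimple.
Choose real numbers $c_0<c_1$, not walls, such that
\[
c_0<\min\{v(\eta),\,-v(\xi-\xi')\},\qquad c_1>\max\{-v(\xi),\,v(\eta-\eta')\}
\]
for all eigenvalues $\xi\ne\xi'$ of $X$ and $\eta\ne\eta'$ of $Y$.
The centralizers of $X_{<-c_0}$ and $Y_{<c_1}$ are commutative.
So exactly one monomial $\mathbf m_X\in R_{c_0}$ belongs to $(X_{<-c_0},0)$, and exactly one monomial $\mathbf m_Y\in R_{c_1}$ belongs to $(0,Y_{<c_1})$.
Each is a product of variables $\lambda_{\nu,1}$, one for each Galois orbit of eigenvalues.

\begin{theorem}\label{thm:main}
Let $F$ be a non-archimedean local field of odd residual characteristic $p>n$.
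Let $r_1<\dots<r_N$ be the walls between $c_0$ and $c_1$.
Then $\Phi(X,Y)$ is the coefficient of $\mathbf m_Y$ in
\[
\WW_{r_N}\circ\dots\circ\WW_{r_1}(\mathbf m_X).
\]
\end{theorem}

\begin{proof}
Put $T=\hat O_X$.
For $c\ge c_0$ not a wall, let $P_c\in R_c$ be the image of $\mathbf m_X$ under the $\WW_r$ with $c_0<r<c$.
We prove the following claim by induction on the gap $I$ containing $c$.
\begin{quote}
\emph{For every $c$-pair $(X',Y')$ with $Y'_{<c_0}=0$, the distribution $\res^{X'}\res_{Y'}T-(P_c)_{X',Y'}$ is negligible on $I$.}
\end{quote}

Let $c=c_0$, so that $Y'=0$.
By Lemma~\ref{lem:slice}, $\res_{X'}O_X$ is either zero or $O_Z$, where $X'+Z$ is conjugate to $X$.
Now $O_Z$ is negligible on $-I$ unless all eigenvalues of $Z$ have valuation greater than $-c_0$.
This happens exactly when $X'$ is conjugate to $X_{<-c_0}$.
In that case $\g_{X'}$ is commutative and $O_Z$ is the Dirac mass at $Z$, which differs from the Dirac mass at $0$ by a distribution negligible on $-I$.
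Taking Fourier transforms gives the claim for $c_0$.

Suppose the claim holds for $r^-$.
Let $(X',Y')$ be an $r$-pair with $Y'_{<c_0}=0$ and with centralizer $\h=\prod\gl_{k_\omega}(E_\omega)$.
Put $S=\res^{X'}\res_{Y'}T$.
We apply Section~\ref{sec:quiver} over each $E_\omega$, and regard $t^r_S$ and $t^{-r}_{\check S}$ as elements of rank $(k_\omega)$ in tensor products of Hall algebras.

If $X''\in\h$ is homogeneous of degree $-r$, then $(X'+X'',Y')$ is an $r^-$-pair, and the descent of $T$ along it is $\res^{X''}S$.
The inductive hypothesis and Lemma~\ref{lem:gap}(c) therefore determine $t^{-r}_{\res_{X''}\check S}$ on nilpotent objects.
By \eqref{eq:block}, letting $X''$ vary determines $t^{-r}_{\check S}$ on all objects.
The result is that $t^{-r}_{\check S}=\iota^-(P_{r^-})$ in rank $(k_\omega)$.
By Lemma~\ref{lem:hall} and Theorem~\ref{thm:finite},
\[
t^r_S=\Fo\iota^-(P_{r^-})=\iota^+(P_{r^+})
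\]
in the same rank.

Let $Y''\in\h$ be homogeneous of degree $r$, and let $(k_\nu)$ be the multiplicities of the $r^+$-pair $(X',Y'+Y'')$.
The variables $h^+$ involve the factors $\varepsilon_\nu$.
So \eqref{eq:block} and Lemma~\ref{lem:gap}(b) show that
\[
\Bigl(\prod_\nu\varepsilon_\nu^{k_\nu}\Bigr)\res_{Y''}S-(P_{r^+})_{X',Y'+Y''}
\]
is negligible on the gap $(r,r')$ above $r$.
The terms of $X'$ have degree at most $-r'$.
Hence Proposition~\ref{prop:exchange}, applied in $\g_{Y'}$ with $b=r$ and $a=r'$, shows that
\[
\res^{X'}\res_{Y'+Y''}T-\psi\pair{X'}{Y''}\,\GG_{\g_{Y'}}(X',Y'')\,\res_{Y''}S
\]
is negligible on the same gap.

It remains to compare the two scalars.
Write $F^n$ as a direct sum of copies of the $E_\nu$, and decompose $\g_{Y'}$ into matrix blocks accordingly.
Each pair of opposite off-diagonal blocks contributes a hyperbolic form.
The diagonal blocks are the algebras appearing in the definition of $\varepsilon_\nu$.
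Thus $\psi\pair{X'}{Y''}\,\GG_{\g_{Y'}}(X',Y'')=\prod\varepsilon_\nu^{k_\nu}$.
Every $r^+$-pair in the claim arises in this way, so the claim holds for $r^+$.

Finally, take $c\ge c_1$ and apply the claim to $(0,Y_{<c})$, whose centralizer is $\mathfrak t=F[Y]$.
It says that the mean value of $\Phi(X,\cdot)$ on $Y+\mathfrak t_c$ is the coefficient in $P_c$ of the monomial belonging to that pair.
Beyond $c_1$, every node that occurs in $P_c$ has first coordinate $0$.
So only \eqref{W1} is used, with all $\varepsilon_\nu=1$, and this coefficient no longer changes.
Letting $c\to\infty$ completes the proof.
\end{proof}

Call a wall \emph{critical} if it equals $-v(\xi-\xi')$ or $v(\eta-\eta')$ for distinct eigenvalues of $X$ or of $Y$, respectively.
By the ultrametric inequality there are at most $2n-2$ critical walls.

\begin{corollary}\label{cor:bounded}
The walls that are not critical contribute only roots of unity in Theorem~\ref{thm:main}.
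Hence $\Phi(X,Y)$ is a sum of terms, each of which is a product of
\begin{itemize}
\item a root of unity and a rational power of $q$,
\item the value at $q$ of a rational function, taken from a finite list that depends only on $n$, and
\item Kloosterman sums $\Kl_m$ at the residues of $(\xi_{-r}\eta_r)^m$, where $\xi$ and $\eta$ are eigenvalues of $X$ and $Y$ and the wall $r$ is critical.
\end{itemize}
The number of terms and the number of factors are bounded in terms of $n$ alone.
\end{corollary}

\begin{proof}
A node whose first coordinate is not a truncated eigenvalue of $X$ never occurs in $P_c$.
A node whose second coordinate is not a truncated eigenvalue of $Y$ cannot contribute to $\mathbf m_Y$.
Set the variables of all such nodes to zero.
At most $n^2$ nodes remain at each stage.

Suppose $r$ is not critical.
Then $\xi_{-r}$ and $\eta_r$ are determined by the preceding terms, so they lie in $F(\xi_{<-r})$ and $F(\eta_{<r})$ respectively.
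Over each $r$-node $\omega$ there remains one node $\nu^-$ below the wall and one node $\nu^+$ above it.
Both have field $E=E_\omega$, and the Weil index in $\varepsilon_{\nu^+}$ is $1$.
We claim that
\[
\WW_r(\lambda_{\nu^-,k})=\psi_E\bigl((\xi_{<-r}+\xi_{-r})\eta_r\bigr)^k\,\lambda_{\nu^+,k}.
\]
If $\xi_{-r}=0$, this is \eqref{W1}.
Otherwise $m=1$.
Writing $q_E$ for the size of the residue field of $E$, we then have $1+\sum A_ku^k=H_0^+(u)/H_0^+(q_Eu)$.
So \eqref{W2} reduces to $\WW(H_z^-(u))=H^+_y(\psi_E(yz)u)$, whether or not $y=0$, and the claim follows.
What is left is a composite of at most $2n-2$ substitutions, each of size bounded in terms of $n$.
\end{proof}

\subsection{Examples}

Let $n=2$, and let $X$ be homogeneous of degree $-r$ with $r\in\frac12+\ZZ$.
Write $\lambda_k$ for the variables at the node $(0,0)$.
Rule \eqref{W2}, with $m=2$ and $l=1$, gives
\begin{equation}\label{eq:gl2}
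\WW_r(\mathbf m_X)=\lambda_1^2-(q+1)q^{r-1/2}\lambda_2+q^{-1/2}\sum_{y\in\FF_q^\times}\Kl_2(yz;\FF_q)\,h^+_{y,1}.
\end{equation}
The first two terms are the familiar expansion near $0$.
The last gives the values at depth $r$; compare \cite{SS,Sp11}.

Now let $n=4$.
Let $X=\xi_{-a}+\xi_{-a'}$ generate a quartic field, with both terms nonzero, $a\in\frac12+\ZZ$, $a'\in\frac14+\frac12\ZZ$ and $a'<a$.
Let $z$ be the residue of $\xi_{-a}^2\varpi^{2a}$.
We consider $Y$ whose eigenvalues have valuation $a$.
At the wall $a'$ we apply \eqref{eq:gl2} over $F(\xi_{-a})$.
In the variables of the wall $a$, the relevant part of the result is
\[
(h^-_{z,1})^2-\kappa\,h^-_{z,2}=\bigl(1-\tfrac\kappa2\bigr)\pp^-_1(z)^2+\tfrac\kappa2\,\pp^-_2(z),\qquad\kappa=(q+1)q^{2(a'-a)-1/2}.
\]
Suppose $Y=Y_1\oplus Y_2$ is homogeneous of degree $a$, and the residues $y_i$ of $Y_i^2\varpi^{-2a}$ are distinct elements of $\FF_q^\times$.
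Then $Y$ is not elliptic, and
\[
\Phi(X,Y)=(2-\kappa)\,q^{-1}\Kl_2(y_1z;\FF_q)\Kl_2(y_2z;\FF_q).
\]
Suppose instead that $Y=\eta_a+\eta_b$ generates a quartic field, with $\eta_b\neq0$, $b\in\frac14+\frac12\ZZ$ and $b>a$.
Let $y$ be the residue of $\eta_a^2\varpi^{-2a}$.
Applying \eqref{W2} at $a$ and \eqref{W1} at $b$ gives
\[
\Phi(X,Y)=(q+1)\,q^{2(a'-b)-3/2}\,\Kl_2(yz;\FF_{q^2}).
\]

\section{Application to characters of $p$-adic groups}\label{sec:char}

\subsection{Review of the reduction to the Lie algebra}

We now impose the hypotheses of \cite{FKS}:
\begin{enumerate}
\item[\textbf{H0}] $F$ is a finite extension of $\mathbb Q_p$, with ramification index $e$;
\item[\textbf{H1}] $p>(2+e)n$.
\end{enumerate}
Every irreducible supercuspidal representation of $G=\GL_n(F)$ is then regular \cite{Moy}, \cite[\S3.7]{Kal19}.
So it has the form $\pi_{(S,\theta)}$, where $S=E^\times$ for an extension $E/F$ of degree $n$, and $\theta$ is a character of $S$ that is admissible in the sense of Howe.
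We use the parametrization given by the twisted Yu construction of \cite{FKS}.

Choose $X\in E$ such that $\theta(\exp Z)=\psi_E(XZ)$ for all $Z\in\mathfrak p_E$.
This condition determines $X_{<0}$, and admissibility implies that $E/F(X_{<0})$ is unramified.
We take $X=X_{<0}+X_0$, where $X_0$ is a root of unity of order prime to $p$ that generates this extension.
Then $X$ is regular, and the differences of its eigenvalues have valuation at most $0$.

Let $\gamma\in G$ be regular semisimple, with Weyl discriminant $D(\gamma)$.
The character $\Theta$ of $\pi_{(S,\theta)}$ vanishes at $\gamma$ unless all eigenvalues of $\gamma$ have the same valuation \cite{Del76}.
If they do, let $\gamma_0$ be the leading homogeneous term of $\gamma$, and write $\gamma=\gamma_0\exp Y$.
This is a topological Jordan decomposition modulo the centre.
Let $J$ be the centralizer of $\gamma_0$.
Then \cite[Theorem 4.3.5]{FKS} (see also \cite[Theorem 1.7]{Kal22}) states that
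\begin{equation}\label{eq:FKS}
|D(\gamma)|^{1/2}\,\Theta(\gamma)=\epsilon_J\sum_{\substack{g\in S\backslash G/J\\ g\gamma_0g^{-1}\in S}}(\Delta_{II}^{\mathrm{abs}}\,\theta)(g\gamma_0g^{-1})\,\Phi^J(g^{-1}Xg,Y).
\end{equation}
Here $\Phi^J$ is our function $\Phi$ for the Lie algebra of $J$.
The factor $\epsilon_J=\epsilon_L(X^*(T_G)_{\mathbb C}-X^*(T_J)_{\mathbb C},\psi)$ is the root number attached to minimal Levi subgroups $T_G$ and $T_J$.
The function
\[
\Delta_{II}^{\mathrm{abs}}(s)=\prod_\alpha\chi''_\alpha\bigl((\alpha(s)-1)/a_\alpha\bigr)
\]
is a product of roots of unity over the Galois orbits of symmetric roots with $\alpha(s)\neq1$.
The data $a_\alpha$ and $\chi''_\alpha$ are given explicitly in terms of $\theta$ in \cite[\S4]{FKS}.
The Kottwitz signs appearing there equal $1$, since $G$ and $J$ are quasi-split.
The canonical measures used there are ours, since both give $1+\g_{x,0+}$ the volume $|\g_{x,0}/\g_{x,0+}|^{-1/2}$.

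\subsection{The character formula}

\begin{theorem}\label{thm:char}
Assume \textbf{H0} and \textbf{H1}.
Let $\pi_{(S,\theta)}$ be any irreducible supercuspidal representation of $\GL_n(F)$, and let $\gamma$ be regular semisimple.
Then $\Theta(\gamma)=0$ unless $\gamma=\gamma_0\exp Y$ as above and $F'=F[\gamma_0]$ is a field.
In that case put $k=n/[F':F]$, so that $Y\in\gl_k(F')$.
For an $F$-embedding $\sigma:F'\to E$, let $X_\sigma\in\gl_k(F')$ be multiplication by $X$ on the $F'$-vector space $E$.
Then
\[
|D(\gamma)|^{1/2}\,\Theta(\gamma)=\epsilon_J\sum_{\sigma:F'\to E}(\Delta_{II}^{\mathrm{abs}}\,\theta)(\sigma\gamma_0)\cdot[\mathbf m_Y]\,\WW_{r_N}\circ\dots\circ\WW_{r_1}(\mathbf m_{X_\sigma}),
\]
where $[\mathbf m_Y]$ extracts a coefficient and the substitutions are those of Theorem~\ref{thm:main} for $\gl_k(F')$.
In particular, $|D(\gamma)|^{1/2}\Theta(\gamma)$ is a sum of terms of the form described in Corollary~\ref{cor:bounded}, each multiplied by a value of $\theta$, and their number is bounded in terms of $n$ alone.
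\end{theorem}

\begin{proof}
The double cosets in \eqref{eq:FKS} correspond to the elements of $E^\times$ that are conjugate to $\gamma_0$.
There are none unless $F[\gamma_0]$ is a field.
If it is a field, these elements are the $\sigma\gamma_0$, the group $J$ is $\GL_k(F')$, and $g^{-1}Xg$ is $J$-conjugate to $X_\sigma$.
Now apply Theorem~\ref{thm:main} and Corollary~\ref{cor:bounded} over $F'$, with the character $\psi_{F'}$.
\end{proof}

\end{document}
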